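\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\Oi}{\Omega^{\circ}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}

\title{On the finite blocking property for piecewise smooth billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A billiard table has the finite blocking property if the trajectories joining any two given points can all be intercepted by finitely many other points. We show that a piecewise smooth planar table has this property if and only if it is an almost integrable polygon, and that every other such table contains two \emph{interior} points that cannot be blocked. Nothing is assumed about the sign of the curvature or about the dynamics. In every dimension, we prove that a piecewise smooth table with the finite blocking property is a rational polyhedron.
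\end{abstract}

\section*{Introduction}

The state of a billiard ball in a table $\Om\subset\R^d$ consists of a position and a direction. In illumination problems (see \cite{Kl}, \cite{To}), one fixes two positions $x$ and $y$, leaves the direction free, and studies the set of trajectories from $x$ to $y$. The pair $(x,y)$ is \emph{blockable} if some finite subset of $\Om\setminus\{x,y\}$ meets all these trajectories. The table has the \emph{finite blocking property} if every pair is blockable, and the \emph{bounded blocking property} if a fixed number of points always suffices.

For flat walls, much is known. Almost integrable polygons have the bounded blocking property (\cite{HS}, \cite{Mo}). Monteil \cite{Mo} and Gutkin \cite{Gu} settled the case of Veech surfaces, and Leli\`evre, Monteil and Weiss \cite{LMW} that of all translation surfaces. Monteil's paper closes by observing that piecewise smooth tables look much harder, as the two foci of an ellipse suggest.

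For curved walls, the closest results are the following. Tabachnikov \cite{Ta} found a non-blockable pair of \emph{boundary} points on any strictly convex arc of a planar table. Dauer and Gerber \cite{DG} showed that two given interior points are not blockable in a \emph{generic} strictly convex planar table. On closed manifolds, Burns and Gutkin \cite{BG} and Lafont and Schmidt \cite{LS} ruled out finite blocking in the presence of positive entropy and in the absence of conjugate points. A general table may mix focusing, dispersing and flat walls, and little is known about its dynamics. For curved walls, the only dynamical fact that we use is Poincar\'e recurrence.

Section \ref{defs} fixes the vocabulary. In section \ref{tab}, we extend Tabachnikov's construction to any dimension, saddle-shaped walls included. Section \ref{local} contains a local lemma (Lemma \ref{loc}): a point that blocks infinitely many trajectories between generic endpoints is a smooth function of these endpoints, and its derivatives are strongly constrained. Sections \ref{disp} and \ref{plane} prove the two main results.

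\medskip
\noindent{\bf Theorem \ref{thd}.} \emph{A piecewise smooth table in $\R^d$ with the finite blocking property is a rational polyhedron.}

\medskip
\noindent{\bf Theorem \ref{th2}.} \emph{For a piecewise smooth planar table $\Om$, these four conditions are equivalent:
\begin{itemize}
\item every pair of interior points is blockable;
\item $\Om$ has the finite blocking property;
\item $\Om$ has the bounded blocking property;
\item $\Om$ is an almost integrable polygon.
\end{itemize}}

The main step of Theorem \ref{th2} is to show that blocking points depend \emph{projectively} on the endpoints. The successive returns of a ray are then confined to finitely many pencils of lines. This forces the ray to pass through a focus of a conic that osculates the wall, which a generic ray never does.

The contribution of this paper concerns curved walls. We treat flat walls in order to complete the statements, and there we rely on \cite{LMW} and on the method of \cite{OA}.

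\section{Definitions and first results}\label{defs}

\subsection{Tables and trajectories}

A \emph{(piecewise smooth) table} is a compact set $\Om\subset\R^d$, $d\ge2$, which is the closure of its connected interior $\Oi$ and satisfies the following conditions. Call a boundary point \emph{regular} if $\Om$ is a $C^\infty$ manifold with boundary near it, and let $\Sigma$ be the set of the other boundary points. We require that $\Sigma$ has zero $(d-1)$-dimensional measure, and that the regular points are dense in $\partial\Om$ and form finitely many connected hypersurfaces of finite area, the \emph{walls}.

A \emph{trajectory} is a finite broken line of positive length, parametrized by arc length. Apart from its ends, it meets $\partial\Om$ exactly at its vertices, where it hits a wall transversally and obeys the law of reflection. Other conventions only add trajectories, so they do not affect our negative results. We write $\ell$ for the length of a trajectory, and $u$ and $v$ for its initial and final directions.

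A \emph{ray} is an element $(x,u)$ of $\Oi\times\Sp^{d-1}$, identified with its forward path. Its \emph{$k$-th chord} is the closed segment between its $k$-th and $(k+1)$-th reflections; the $0$-th chord starts at $x$. The rays having at least $m+1$ reflections form an open set $\mathcal R_m$. A \emph{collision} is a point of a wall together with a transverse incoming direction.

We use the following classical facts (see \cite{CFS}, chapter 6). The billiard map, which sends a collision to the next one, is an injective local diffeomorphism. Almost every ray goes on forever. The billiard map and the billiard flow preserve finite smooth measures, so almost every ray is recurrent.

\subsection{Curvature and Jacobi fields}

Near a regular point $q$, write $\Om=\{F\le0\}$ with $|\nabla F|=1$. For a unit tangent vector $e$, set $\kappa(q,e)=D^2F(q)(e,e)$. The point $q$ is \emph{curved} if $\kappa(q,e)\ne0$ for some $e$, and \emph{focusing} if $\kappa(q,e)>0$ for some $e$.

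A \emph{Jacobi field} $J$ is the component orthogonal to the velocity of a first-order variation of a trajectory. We identify the successive orthogonal hyperplanes by means of the reflections. Then $J$ is continuous, is affine on each chord, and at each collision
$$J'(t+)-J'(t-)=KJ(t).$$
The symmetric operator $K$ depends continuously on the collision. It is non-zero exactly at curved points, and non-negative at points that are not focusing (see \cite{Wo}).

Two times are \emph{conjugate} if a non-zero Jacobi field vanishes at both. A trajectory between interior points is \emph{non-degenerate} if its ends are not conjugate. This means that the map $(x,u,\ell)\mapsto(x,y)$, where $y$ is the final point, is a local diffeomorphism.

If there is no focusing point, $\langle J,J'\rangle$ has derivative $|J'|^2$ and non-negative jumps, so there are no conjugate times. In the plane, a non-zero Jacobi field has at most one zero on each chord, and two Jacobi fields with a common zero are proportional.

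\subsection{Polyhedra}

If $\Om$ has no curved point, its boundary lies in finitely many hyperplanes, so $\Om$ is a \emph{polyhedron}, that is, a finite union of convex polytopes. Let $G$ be the group generated by the reflections in the walls, $W$ the group of linear parts of $G$, and $T$ the subgroup of translations. The polyhedron is \emph{rational} if $W$ is finite, and \emph{almost integrable} if moreover $T$ is discrete. We recall the midpoint argument of \cite{HS} and \cite{Mo}.

\begin{prop}\label{easy}
An almost integrable polyhedron has the bounded blocking property.
\end{prop}

\begin{pf}
a trajectory from $x$ to $y$ contains one that meets $\{x,y\}$ only at its ends. The latter unfolds to a segment $[x,gy]$ with $g\in G$, so its midpoint lies in the $G$-orbit of $(x+gy)/2$. As $T/2T$ has at most $2^d$ elements, there are at most $2^d|W|$ such orbits. Each of them meets $\Om$ in a uniformly bounded number of points.
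\end{pf}

\subsection{Perfect foci}

An ellipse refocuses the light of two special points. We need to exclude that a table does so for an open set of points.

Fix a countable family of closed balls $I\subset\Sp^{d-1}$ whose interiors form a basis of the topology. For $m\ge1$, let $\Phi(I,m)$ be the set of $x$ such that $\{x\}\times I\subset\mathcal R_m$ and the $m$-th chords of all these rays have a common point. This set is closed in the open set $\{x:\{x\}\times I\subset\mathcal R_m\}$. We say that $\Om$ has a \emph{perfect focus} of order $m$ if some $\Phi(I,m)$ has an interior point. If there is no perfect focus, the union $\Phi$ of all the $\Phi(I,m)$ is meagre.

The common point is conjugate to $x$ along each of the rays. Hence a table without focusing points has no perfect focus.

\begin{lem}\label{nofocus}
If every pair of interior points of a planar table is blockable, then the table has no perfect focus.
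\end{lem}

\begin{pf}
suppose that $\Phi(I,m)$ contains a non-empty open set $U$, with $m$ minimal. For $x\in U$, the common point $f(x)$ is conjugate to $x$. It is therefore unique, and depends continuously on $x$.

When $x$ slides along a fixed ray, the Jacobi fields vanishing at $x$ are pairwise non-proportional, so $f(x)$ takes distinct positions on the $m$-th chord. At most two of them lie on $\partial\Om$. After shrinking $U$, we may thus assume that $f(U)\subset\Oi$.

Let $x\in U$. Each $u\in I$ gives a trajectory from $x$ to $f(x)$ with $m$ reflections. A point $p\notin\{x,f(x)\}$ lies on its first segment for at most one $u$. It lies on its last segment for at most two $u$, because the billiard map is injective.

Since $(x,f(x))$ is blockable, $I$ is covered, up to a finite set, by finitely many closed sets of the form
$$\{u\in I:\ p\text{ lies on the $k$-th chord of }(x,u)\},\qquad 1\le k<m.$$
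One of them contains an interval. So $U$ is covered by the sets $\Phi(I',k)$ with $1\le k<m$. This is absurd if $m=1$. Otherwise, by Baire's theorem, it contradicts the minimality of $m$.
\end{pf}

\section{Some remarks around Tabachnikov's theorem}\label{tab}

Tabachnikov \cite{Ta} considers the trajectories with $n$ links that creep along a convex planar arc. Their vertices are equally spaced, in a suitable coordinate, up to an error $O(n^{-2})$, and an arithmetic argument concludes. We follow the same plan. To obtain both the trajectories and the error term on an arbitrary wall, we use the two involutions of Melrose \cite{Me}, and the fact that a time-symmetric numerical scheme has order at least two \cite{HLW}.

\begin{prop}\label{foc}
A table with a focusing point has a non-blockable pair of boundary points.
\end{prop}

\begin{pf}
let $\kappa(q_0,e_0)>0$. For $q$ on the wall near $q_0$, write a unit vector near $e_0$ as $u=\sqrt{1-h^2}\,e-h\nabla F(q)$, where $e$ is a unit tangent vector. Put $p=(q,e)$, read in local coordinates. We have
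$$F(q+su)/s=-h+\tfrac s2D^2F(q)(u,u)+O(s^2).$$
By the implicit function theorem, this function of $s$ has a unique small root $s(p,h)$. The root is smooth and equals $2h/\kappa(p)+O(h^2)$.

Since $F$ is strictly convex along the line, $S(q,u)=(q+su,u)$ is an involution. It fixes the set $\{h=0\}$ pointwise and changes $h$ into $-h+O(h^2)$. Let $R(p,h)=(p,-h)$. For $h>0$, the map $\mathcal T=RS$ is the billiard map on outgoing vectors. It satisfies $R\mathcal TR=\mathcal T^{-1}$ and
$$\mathcal T(p,h)=\big(p+h\,a(p)+O(h^2),\ h+h^2b(p)+O(h^3)\big),$$
where the $q$-component of $a(p)$ is $2e/\kappa(p)$.

Set $h=\varepsilon\eta$. In the coordinates $(p,\eta)$, the map $\mathcal T$ becomes a family that is smooth across $\varepsilon=0$:
$$\mathcal T_\varepsilon=\mathrm{id}+\varepsilon\zeta+\varepsilon^2\theta+O(\varepsilon^3),\qquad\zeta(p,\eta)=(\eta\,a(p),\eta^2b(p)).$$
The symmetry reads $\mathcal T_{-\varepsilon}\mathcal T_\varepsilon=\mathrm{id}$, which gives $2\theta=D\zeta\cdot\zeta$. So $\mathcal T_\varepsilon=\varphi_\varepsilon+O(\varepsilon^3)$, where $\varphi_t$ is the flow of $\zeta$. By the discrete Gronwall inequality, for $p$ near $(q_0,e_0)$ and $\eta$ small,
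\begin{equation}\label{scheme}
(\mathcal T_{1/n})^k=\varphi_{k/n}+O(n^{-2})\qquad\text{uniformly for }0\le k\le n.
\end{equation}

For $\xi=(e,\eta)$, let $\Psi(\xi)$ and $\Psi_n(\xi)$ be the $q$-components of $\varphi_1(q_0,\xi)$ and of $(\mathcal T_{1/n})^n(q_0,\xi)$. Then $\Psi(\xi)$ is the sum of $q_0+2\eta e/\kappa(q_0,e)$ and of $\eta^2$ times a smooth map. Fix $\xi_0=(e_0,\eta_0)$ with $\eta_0>0$ small. Then $\Psi$ is a local diffeomorphism at $\xi_0$. Moreover, the $q$-component $c(t)$ of $\varphi_t(q_0,\xi_0)$ satisfies $\langle c'(t),e_0\rangle>0$ on $[0,1]$. We claim that $x=c(0)$ and $y=c(1)$ cannot be blocked.

In a chart, the map $\xi\mapsto\Psi^{-1}(y+\Psi(\xi)-\Psi_n(\xi))$ sends a ball of radius $Cn^{-2}$ about $\xi_0$ into itself. Brouwer's theorem gives a solution of $\Psi_n(\xi)=y$ in this ball. For each large $n$, we obtain a trajectory $\gamma_n$ from $x$ to $y$ with $n$ links. By \eqref{scheme}, its $k$-th vertex is $c(k/n)+O(n^{-2})$.

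Consider a finite set avoiding $x$ and $y$. Those of its points that lie on infinitely many $\gamma_n$ are of the form $c(t_j)$ with $0<t_j<1$. Such a point is on the wall, so it can only meet $\gamma_n$ at a vertex, and then $\dist(nt_j,\Z)=O(1/n)$. By Dirichlet's theorem, there are arbitrarily large $m$ for which all the $mt_j$ are as close to $\Z$ as we wish. For $n=m+1$, we get $\dist(nt_j,\Z)\ge\frac12\dist(t_j,\Z)$ for all $j$. Hence $\gamma_n$ avoids the finite set.
\end{pf}

This proof says nothing about interior points, or about tables without focusing points. The next section provides a tool for both.

\section{A local lemma}\label{local}

\begin{lem}\label{loc}
Assume either that $\Om$ has no focusing point, or that $d=2$ and $\Om$ has no perfect focus. There are a comeagre set of pairs in $\Oi\times\Oi$, called generic, and a countable family $\mathcal Z$ of smooth maps from open subsets of $\Oi\times\Oi$ to $\R^d$, with the following property.

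Let $(x,y)$ be generic, and let $p\notin\{x,y\}$ lie on infinitely many trajectories from $x$ to $y$. Then $p=z(x,y)$ for some $z\in\mathcal Z$ such that:
\begin{enumerate}
\item[(a)] the partial derivatives $A=\partial_xz(x,y)$ and $B=\partial_yz(x,y)$ are invertible;
\item[(b)] if a trajectory from $x$ to $y$ meets $p$ at time $\tau$ on a segment of direction $w$, then $Au$ and $Bv$ are parallel to $w$, and every Jacobi field satisfies
$$J(\tau)=AJ(0)+BJ(\ell)\pmod{\R w};$$
\item[(c)] if $d=2$, then $\det\big(B\xi,\partial_y^2z(x,y)(\xi,\xi)\big)=0$ for every $\xi\in\R^2$.
\end{enumerate}
\end{lem}

In (b), the values of $J$ are regarded as vectors of $\R^d$ orthogonal to $u$, $w$ and $v$.

\medskip
\begin{pf}
a non-degenerate trajectory extends to a smooth family of trajectories indexed by an open set of pairs $(x,y)$. We call such a family a \emph{branch}. Countably many branches contain all the non-degenerate trajectories.

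Take two segments of two of these branches. On the open set where both are defined and are not parallel, let $z(x,y)$ be the point of the first line that is closest to the second line. These maps form $\mathcal Z$.

Each of the following countably many conditions defines a closed subset of an open set of pairs:
\begin{itemize}
\item $x$, or $y$, or a given $z(x,y)$, lies on a given closed segment of a given branch;
\item $\partial_xz=0$, or $\partial_yz=0$, for a given $z\in\mathcal Z$.
\end{itemize}
Call a pair generic if all the trajectories joining it are non-degenerate, and if each of these conditions that holds at the pair also holds in a neighbourhood. The ends of the degenerate trajectories form a $\sigma$-compact set, which is null by Sard's theorem. The boundary of a closed set is nowhere dense. So the generic pairs form a comeagre set.

Let $(x,y)$ be generic. No trajectory from $x$ to $y$ returns to $x$. Otherwise, the nearby trajectories of its branch would return to their own initial points. Their initial rays fill an open set, so there would be a perfect focus. By symmetry, no such trajectory meets $y$ before its end.

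It follows that a trajectory from $x$ to $y$ is determined by $u$, and also by $v$, and that each line through $p$ carries a segment through $p$ of only finitely many of them. In particular, two non-parallel segments pass through $p$. They define a map $z\in\mathcal Z$ with $z(x,y)=p$.

Take any trajectory through $p$. By genericity, $z(x',y')$ lies on the corresponding segment of its branch for all $(x',y')$ near $(x,y)$. Differentiation gives
$$A\,\delta x+B\,\delta y=J(\tau)\pmod{\R w},$$
where $J$ is the Jacobi field whose end values are the components of $\delta x$ and $\delta y$ orthogonal to $u$ and $v$. For $(\delta x,\delta y)=(u,0)$ or $(0,v)$, this field is zero. This proves (b).

For (a), it is enough to treat $A$, since time reversal exchanges $A$ and $B$. We consider the two hypotheses in turn.

First case: there is no focusing point. If $A\,\delta x=0$, the Jacobi field associated with $(\delta x,0)$ vanishes at $\tau$ and at $\ell$, so it is zero. Thus $\delta x$ is parallel to infinitely many different directions $u$, and $\delta x=0$.

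Second case: $d=2$ and there is no perfect focus. If $A$ had rank one, its image would contain $w$ for all but two of the trajectories through $p$, which is impossible. If $A=0$, then by genericity $z(x',y')=f(y')$ near $(x,y)$. Reversing a branch, we get an open set of rays $(y',-v')$ that pass through $f(y')$ on a chord of fixed index. This index is not $0$, because $f(y')\ne y'$ and the direction varies. So there is a perfect focus, a contradiction.

Finally, moving $y$ along the last segment does not change the lines of the trajectory. So $t\mapsto z(x,y+tv)$ stays on a line, and the cubic form in (c) vanishes at $\xi=v$. A binary cubic form that vanishes in infinitely many directions is zero.
\end{pf}

\section{Finite blocking property in any dimension}\label{disp}

\subsection{Dispersing walls}

\begin{prop}\label{dispersing}
Assume that $\Om$ has no focusing point. Let $\mathcal G$ be the open set of interior pairs that are joined by a trajectory reflecting at a curved point. The blockable pairs form a meagre subset of $\mathcal G$.
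\end{prop}

\begin{pf}
fix a rational $\delta>0$. Define the \emph{weight} of a trajectory as the largest number of its collisions that satisfy $\tr K>\delta$ and are more than one unit of time apart. Let $\mathcal G_N$ be the set of interior pairs joined by a trajectory of weight at least $N$. It is open, since all trajectories are non-degenerate.

The set $\mathcal G_N$ is dense in $\mathcal G_1$. Indeed, a trajectory of positive weight can be approximated by the beginning of a recurrent ray. This ray follows it closely infinitely many times, and we may stop at the end of a late passage. As $\mathcal G$ is the union over $\delta$ of the sets $\mathcal G_1$, it suffices to show that a generic pair in $\bigcap_N\mathcal G_N$ is not blockable. For this, we prove that the trajectories through a point $p$ as in Lemma \ref{loc} have bounded weight.

Along such a trajectory, let $\mathbf J$ be a matrix whose columns are a basis of the Jacobi fields vanishing at $\ell$. By Lemma \ref{loc}, the map $\R^d/\R u\to\R^d/\R w$ induced by $A$ is $\mathbf J(\tau)\mathbf J(0)^{-1}$. Hence
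\begin{equation}\label{det}
\left|\frac{\det\mathbf J(\tau)}{\det\mathbf J(0)}\right|=\frac{|\det A|}{|Au|}\ge\frac{|\det A|}{\|A\|}>0 .
\end{equation}

For $t<\ell$, the operator $S=-\mathbf J'\mathbf J^{-1}$ is symmetric and positive definite. It satisfies $S'=S^2$ along chords and $S(t-)=S(t+)+K$ at collisions. Let $\sigma=\tr S=-(\log|\det\mathbf J|)'$. The function $1/\sigma$ has derivative at least $-1$ and non-negative jumps. If $\tr K>\delta$ at a time $t\ge1$, we thus have $\sigma(t-s)\ge1/(s+1/\delta)$ for $0<s\le1$, and
$$\int_{t-1}^t\sigma\ge\log(1+\delta).$$
So \eqref{det} bounds, in terms of $A$ and $\delta$ only, the number of collisions counted by the weight in $[1,\tau)$. In the same way, $B$ bounds their number in $(\tau,\ell-1]$. At most three others remain.
\end{pf}

\subsection{Flat walls}

For triangles, the next lemma is proved in \cite{OA}. The energy inequality below comes from that paper, which builds on the Fourier analysis of Forni and Moll \cite{FM}. We apply it in each tangent $2$-plane, with a logarithmic cutoff.

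\begin{lem}\label{erg}
In a polyhedron, a measurable set of rays that is invariant under the billiard flow coincides almost everywhere with $\Oi\times E$, where $E\subset\Sp^{d-1}$ is $W$-invariant.
\end{lem}

\begin{pf}
glue two copies of $\Om\setminus\Sigma$ along the walls. We get a flat manifold whose geodesics project to trajectories. Let $\mathcal F$ be its bundle of orthonormal pairs $(e_1,e_2)$, with its natural finite measure $\mu$.

Parallel transport along the geodesics tangent to $e_1$ and to $e_2$ defines, almost everywhere, two measure-preserving flows $X_s$ and $Y_t$. Let $X$ and $Y$ be their skew-adjoint generators in $L^2(\mu)$. The circle acts on $\mathcal F$ by rotating each pair in its plane. We write $f=\sum f_n$ for the associated Fourier decomposition.

\emph{First step: the energy inequality.} For $c>0$, consider the frames from which all geodesics of length $c$ tangent to the plane $(e_1,e_2)$ are defined. Let $\mathcal D_c$ be the space of functions that vanish outside this set and lie in the domains of $X$ and $Y$.

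On such functions, small translations in the plane compose as in $\R^2$. This has two consequences. First, differentiating
$$\langle f\circ X_s,f\circ Y_{-t}\rangle=\langle f\circ Y_t,f\circ X_{-s}\rangle$$
shows that $\langle Xf,Yf\rangle$ is real. So the operators $\eta_\pm=(X\mp iY)/2$ satisfy $4\|\eta_\pm f\|^2=\|Xf\|^2+\|Yf\|^2$. Second, rotations preserve $\mathcal D_c$ and transform $(X,Y)$ as they transform $(e_1,e_2)$. So $f_n\in\mathcal D_c$, and $\eta_\pm$ shifts the Fourier index by $\pm1$.

For $f\in\mathcal D_c$, put $a_k=\eta_+f_{k-1}$ and $b_k=\eta_-f_{k+1}$. Then $(Xf)_k=a_k+b_k$, $(Yf)_k=i(a_k-b_k)$ and $\|b_k\|=\|a_{k+2}\|$. By telescoping,
\begin{equation}\label{energy}
\tfrac14\|Yf_n\|^2\le\|a_{n+1}\|^2+\|a_{n+2}\|^2=\sum_{k>n}\operatorname{Re}\langle a_k+b_k,a_k-b_k\rangle\le\|Xf\|\,\|Yf\|.
\end{equation}

\emph{Second step: rectangles.} Call a frame $\omega$ \emph{$(a,b)$-regular} if $Y_tX_s\omega$ is defined for all $|s|\le a$ and $|t|\le b$. The two flows commute on such a rectangle. We claim that the other frames have measure at most $Cab$.

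The $\varepsilon$-neighbourhood of $\Sigma$ has volume $O(\varepsilon^2)$. Let $\alpha_\varepsilon(\omega)$ be the area of the set of $(s,t)$ in the rectangle for which $Y_tX_s\omega$ is defined and lies over this neighbourhood. By invariance of $\mu$, we have $\int\alpha_\varepsilon\,d\mu\le Cab\,\varepsilon^2$.

Suppose that the $X$-orbit of $\omega$ is complete and that $\omega$ is not regular. Take the largest rectangle $[-a,a]\times(-t_0,t_0)$ on which $Y_tX_s\omega$ is defined. It runs into $\Sigma$ at a point of its boundary, so $\alpha_\varepsilon(\omega)\ge\pi\varepsilon^2/4$ for small $\varepsilon$. Fatou's lemma proves the claim.

\emph{Third step: the cutoff.} Let $g$ be the indicator of the invariant set, lifted to $\mathcal F$ as a function of the position and of $e_1$. For $L\ge1$, put
$$\rho(\omega)=\sup\{r\le1:\ \omega\text{ is }(rL,r/L)\text{-regular}\}.$$
Then $\mu(\rho<r)\le Cr^2$. The function $\rho$ is $1/L$-Lipschitz along $X_s$ and $L$-Lipschitz along $Y_t$.

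For $0<\delta<1/2$, let $\chi$ equal $0$ where $\rho\le\delta^2$, equal $1$ where $\rho\ge\delta$, and be affine in $\log\rho$ in between. The integral of $\rho^{-2}$ over $\{\delta^2\le\rho\le\delta\}$ is at most $C|\log\delta|$. Therefore
$$L\|X\chi\|+L^{-1}\|Y\chi\|\le C|\log\delta|^{-1/2}.$$

Let $h=\delta^2/(2L)$, $g^*=h^{-1}\int_0^hg\circ Y_t\,dt$ and $f=\chi g^*$. Where $\rho>3\delta^2/4$, commutation and the invariance of $g$ give $g^*\circ X_s=g^*$ for small $s$. Thus $f\in\mathcal D_h$, with
$$Xf=g^*X\chi,\qquad Yf=g^*Y\chi+\chi\,(g\circ Y_h-g)/h.$$
By \eqref{energy},
$$\|Yf_n\|^2\le C|\log\delta|^{-1}+C\delta^{-2}\|g\circ Y_h-g\|.$$

Let $L\to\infty$, and then $\delta\to0$. We get $f\to g$ and $Yf_n\to0$ in $L^2$. Since $Y$ is closed, every $g_n$ is $Y_t$-invariant, and so is $g$. In a flat chart, the derivatives of $g$ along $e_1$ and along almost every $e_2\perp e_1$ therefore vanish, so $g$ does not depend on the position. Since $\Oi$ is connected, $g$ depends there only on the direction. The charts that cross the walls give the invariance under $W$.
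\end{pf}

\begin{prop}\label{irr}
In a polyhedron that is not rational, the blockable interior pairs form a meagre set.
\end{prop}

\begin{pf}
let $I$ and $I'$ be open sets of directions such that $gI$ meets $I'$ for some $g\in W$. Let $U,V\subset\Oi$ be non-empty and open. The forward orbit of $U\times I$ is invariant up to a null set, because the measure is finite. By Lemma \ref{erg}, it meets $V\times I'$. So the pairs joined by a trajectory with $(u,v)\in I\times I'$ form a dense open set.

Let $I$ and $I'$ run through a countable basis. We find that, for a comeagre set of generic pairs, the closure of the set of all $(u,v)$ contains the graph of every $g\in W$.

Suppose that such a pair is blockable. By Lemma \ref{loc}, there are finitely many invertible matrices $C_j=B_j^{-1}A_j$ such that, apart from finitely many trajectories, $v$ is parallel to some $C_ju$. For each $g\in W$, there is then a $j$ such that $gu$ is parallel to $C_ju$ for an open set of $u$. So $g$ is a scalar multiple of $C_j$, and $W$ is finite.
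\end{pf}

\begin{thm}\label{thd}
A piecewise smooth table in $\R^d$ with the finite blocking property is a rational polyhedron.
\end{thm}

\begin{pf}
Proposition \ref{foc} excludes focusing points. Proposition \ref{dispersing} then excludes curved points, since one of them would make $\mathcal G$ non-empty. So the table is a polyhedron, and Proposition \ref{irr} applies.
\end{pf}

\section{Finite blocking property in the plane}\label{plane}

In this section $d=2$, and we view $\R^2$ inside the projective plane. A \emph{pencil} is the set of lines through a point, its \emph{centre}, which may be at infinity.

\begin{lem}\label{pencil}
Assume that $\Om$ has no perfect focus. Let $\mathcal O$ be an open set of interior pairs in which the blockable pairs are not meagre. There exist open discs with $U\times V\subset\mathcal O$, a number $L$, and for each $x\in U$ a finite union $\Lambda(x)$ of projective lines, with the following property.

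For any ray $(x,u)$ with $x\in U$, consider the lines carrying those of its chords that begin after time $L$ and meet $V$. All but finitely many of these lines belong to finitely many pencils centred in $\Lambda(x)$.
\end{lem}

\begin{pf}
take a generic blockable pair in $\mathcal O$ and a finite set that blocks it. By Lemma \ref{loc}, the blocking points that lie on infinitely many trajectories give a finite set $Z\subset\mathcal Z$. The other blocking points only meet trajectories of length at most some integer $L$.

There are countably many possibilities for $(Z,L)$. So one of them occurs for a set of pairs that is dense in a product of discs $U\times V\subset\mathcal O$. After shrinking the discs around one such pair, every $z\in Z$ is defined on $U\times V$, and its derivatives $A$ and $B$ are invertible there. By continuity:
\begin{itemize}
\item identity (c) of Lemma \ref{loc} holds on all of $U\times V$;
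\item for every non-degenerate trajectory from $U$ to $V$ of length greater than $L$, there is a $z\in Z$ such that $v$ is parallel to $B^{-1}Au$.
\end{itemize}

By the first point, the local diffeomorphism $z_x=z(x,\cdot)$ sends the segments of $V$ to curves of zero curvature. By the local form of the fundamental theorem of projective geometry, $z_x$ is the restriction of a projective transformation. This transformation depends smoothly on $x$, since it is determined by the images of four points.

Fix $x\in U$ and $z\in Z$. The vector field $y\mapsto B^{-1}Au$ is the derivative at $s=0$ of $z_x^{-1}\circ z_{x+su}$. It is therefore induced, in homogeneous coordinates, by a $3\times3$ matrix $N(u)$. This matrix is defined up to a scalar matrix and depends linearly on $u$. It is not scalar when $u\ne0$, because the field does not vanish. The line $\{\psi=0\}$, where $\psi$ is a linear form on $\R^3$, is tangent to the field at its point $[\mathbf y]$ if and only if $\psi(N(u)\mathbf y)=0$.

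Take a chord as in the statement, carried by $\{\psi=0\}$. Infinitely many of its points lie in $V$, and at most one of them is conjugate to $x$. By the second point, the line is tangent at two distinct points to the field given by the same $z\in Z$. Then $\psi N(u)$ vanishes on $\ker\psi$, so $\psi$ is a left eigenvector of $N(u)$.

A non-scalar $3\times3$ matrix has finitely many left eigendirections, apart from at most one two-dimensional eigenspace. The latter occurs when $N(u)=k\,\mathrm{Id}+P\phi$, for a non-zero vector $P$ and a non-zero linear form $\phi$. It is then the pencil with centre $[P]$.

It remains to locate these centres when $u$ varies and $x$, $z$ are fixed. We may assume that centres exist for two independent vectors $u_1$ and $u_2$, and normalize $N$ so that $N(u_i)=P_i\phi_i$. Suppose that
$$sP_1\phi_1+tP_2\phi_2=k\,\mathrm{Id}+P\phi .$$
If $k=0$, then $P$ lies in the span of $P_1$ and $P_2$. If $k\ne0$, both sides have rank exactly $2$, and comparing their kernels gives $\R P=\ker\phi_1\cap\ker\phi_2$. So the centres lie in the union of one line and one point. As $Z$ is finite, this provides $\Lambda(x)$.
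\end{pf}

\begin{prop}\label{curved}
Let $\Om$ be a planar table with a curved point and without perfect focus. There is a non-empty open set of interior pairs in which the blockable pairs are meagre.
\end{prop}

\begin{pf}
assume the contrary, so that Lemma \ref{pencil} applies to every non-empty open set of interior pairs. Fix an open arc $\Gamma$ of a wall, with nowhere vanishing curvature, that meets each line in at most two points.

\emph{First step: two windows.} Apply Lemma \ref{pencil} to the set of pairs $(x,y)$ such that $y\ne x$ lies on the $0$-th chord of a ray from $x$ whose first reflection is on $\Gamma$. We obtain $U_1\times V_1$.

The rays from $U_1$ whose $0$-th chord meets $V_1$ form an open set. Stop them at an interior point of their next chord that is not conjugate to the origin. The resulting pairs of ends form a non-empty open set. A second application of the lemma gives $U\times V_2$ inside it, with $U\subset U_1$.

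Call a collision on $\Gamma$ \emph{good} if its incoming chord meets $V_1$ and its outgoing chord meets $V_2$. This is an open condition. The rays from $U$ whose first collision is good form a non-empty open set $\mathcal R$. Let $L$ be the larger of the two constants, and $\Lambda(x)$ the union of the two families of lines.

\emph{Second step: the choice of a ray.} At each $q\in\Gamma$ there is a unique conic having five-point contact with $\Gamma$, and it is non-degenerate. It has at most two foci; for a parabola, we count the point at infinity of the axis as a focus. Call a collision at $q$ \emph{focal} if its incoming line contains one of these foci. The focal collisions form a Borel set with at most two elements over each $q$. By the Kuratowski--Ulam theorem \cite{Ox}, this set is meagre.

A comeagre set of rays in $\mathcal R$ has the following properties:
\begin{itemize}
\item the ray has infinitely many collisions, and the first one is a limit of later ones;
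\item it is not periodic;
\item none of its collisions is focal.
\end{itemize}
Indeed, the first property defines a $G_\delta$ set of full measure. The rays of a given period are nowhere dense, since an open set of them would give a perfect focus. The third property is comeagre because the map from a ray to its $k$-th collision is a submersion.

By the Kuratowski--Ulam theorem, we can fix $x\notin\Phi$ such that these properties hold for a comeagre set of directions in the non-empty fibre of $\mathcal R$ over $x$. The set $\Gamma\cap\Lambda(x)$ is finite. Since $x\notin\Phi$, the directions whose $k$-th reflection takes place at a given point are nowhere dense. So we can choose a ray $(x,u)\in\mathcal R$ that has the three properties and never reflects at a point of $\Gamma\cap\Lambda(x)$.

\emph{Third step: two pencils.} Let $\mathcal C$ be the set of good collisions of this ray whose incoming chord begins after time $L$. By recurrence and continuity, every collision of the ray is a limit of later ones, and these are pairwise distinct. So $\mathcal C$ is non-empty and has no isolated point.

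A line is the incoming or outgoing line of only finitely many collisions on $\Gamma$. By Lemma \ref{pencil}, $\mathcal C$ is thus the union of a finite set and of finitely many classes of the following kind: all the incoming lines of the class pass through one point $P_1\in\Lambda(x)$, and all its outgoing lines pass through one point $P_2\in\Lambda(x)$.

In a metric space without isolated points, a discrete subset is nowhere dense, so finitely many such subsets cannot cover the space. Hence one class contains a collision $c$ and collisions $c_n\ne c$ that converge to $c$. Let $q$ and $q_n$ be their points on $\Gamma$. By the choice of the ray, $q\notin\{P_1,P_2\}$. Near $c$, a collision of the class is therefore determined by its point, and $q_n\ne q$ for large $n$.

\emph{Fourth step: the conic.} Define smooth functions $r_1$ and $r_2$ near $q$ as follows. If $P_i$ is finite, $r_i$ is plus or minus the distance to $P_i$. If $P_i$ is at infinity, $r_i$ is an affine function whose gradient is a unit vector in the direction $P_i$. Choose the signs so that $\nabla r_1(q)$ and $\nabla r_2(q)$ are the incoming and outgoing directions of $c$. By continuity, the same holds for $c_n$ at $q_n$ when $n$ is large.

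By the law of reflection, $\nabla(r_1-r_2)$ is a non-zero normal vector to $\Gamma$ at $q$ and at the $q_n$. So the derivative of $r_1-r_2$ along $\Gamma$ has zeros that accumulate at $q$. By Rolle's theorem, it vanishes to infinite order at $q$. The level curve of $r_1-r_2$ through $q$ is therefore smooth and has contact of infinite order with $\Gamma$.

In particular, this level curve is not straight. So it is an arc of an ellipse, a hyperbola or a parabola with foci $P_1$ and $P_2$, and this conic is the osculating conic of $\Gamma$ at $q$. Since the incoming line of $c$ contains $P_1$, the collision $c$ is focal. This contradicts the choice of the ray.
\end{pf}

\begin{thm}\label{th2}
For a piecewise smooth planar table $\Om$, these four conditions are equivalent:
\begin{itemize}
\item every pair of interior points is blockable;
\item $\Om$ has the finite blocking property;
\item $\Om$ has the bounded blocking property;
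\item $\Om$ is an almost integrable polygon.
\end{itemize}
\end{thm}

\begin{pf}
in view of Proposition \ref{easy}, we only have to derive the last condition from the first one. By Lemma \ref{nofocus}, there is no perfect focus. By Proposition \ref{curved}, there is no curved point, so $\Om$ is a polygon. It is rational by Proposition \ref{irr}.

Let $M$ be the compact translation surface obtained by unfolding $\Om$ into $|W|$ copies (see \cite{Mo}, section 1). Two interior points of one copy are blocked in $M$ by the preimages of the vertices and of a blocking set in $\Om$. We now use Theorem 1 of \cite{LMW}: \emph{if all the pairs in a non-empty open subset of $M\times M$ are finitely blocked, then $M$ is a branched translation covering of a torus.} So the holonomy vectors of the closed paths of $M$ lie in a lattice.

An element of $T$ is a product of reflections in walls whose linear part is trivial. Since $\Oi$ is connected, we can cross the corresponding walls one after the other. This gives a closed path in $M$ whose holonomy vector is the given translation. Hence $T$ is discrete.
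\end{pf}

\section{Further remarks}

The failure of finite blocking does not need an uncountable family of trajectories, such as the one between the foci of an ellipse. A generic pair is joined by at most countably many trajectories, and Propositions \ref{dispersing} and \ref{curved} produce non-blockable generic pairs.

On the other hand, a curved table may have blockable pairs. In a disc, the trajectories from the centre to another point stay on one diameter, and two points close to the centre block them. In the room of L.~and R.~Penrose \cite{Pe}, there is even an open set of pairs joined by no trajectory at all. So the open set in Proposition \ref{curved} should not be expected to consist of all interior pairs.

\section*{Conclusion}

Theorem \ref{th2} completes the classification for piecewise smooth planar tables. Theorem \ref{thd} is weaker in two ways. It does not decide which rational polyhedra have the finite blocking property, and it uses boundary points when there is a focusing wall. Does every table in $\R^d$ with a focusing point contain a non-blockable pair of interior points? The missing step is part (c) of Lemma \ref{loc}, since infinitely many directions need not be Zariski dense when $d\ge3$.

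Two questions are left in the plane. Can a table have a perfect focus? Do the blockable pairs of a smooth strictly convex table always form a set of measure zero?

\end{document}
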